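# Almost every Hamiltonian cycle of a spatial complete graph is knotted, and the Frisch–Wasserman–Delbrück conjecture for confined polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every embedding of a large complete graph $K_n$ in $\mathbb R^3$, each knot type accounts for at most a fraction $\exp(-n^{1/150})$ of the Hamiltonian cycles. This settles the Frisch–Wasserman–Delbrück conjecture for Millett's uniform random polygon, and for every random jump model in general position. The same method proves the conjecture for equilateral polygons confined to a fixed ball of radius greater than 1. It also gives stretched-exponential bounds for random grid diagrams and the Petaluma model. The proof turns Flapan's method for forcing one complicated knot in a spatial graph into an anti-concentration theorem for the Conway polynomial.

## 1. Introduction

### The problem and previous results

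The Frisch–Wasserman–Delbrück conjecture [FW, De] says that a long random closed curve is knotted with probability tending to 1. It is known for the following models, among others:

- lattice polygons, where the unknot is exponentially rare (Sumners–Whittington [SW], Pippenger [Pi]);
- unconfined Gaussian and equilateral polygons, where the unknot has probability at most $\exp(-n^{\varepsilon})$ (Diao–Pippenger–Sumners [DPS], Diao [Di]);
- random knot diagrams (Chapman [Ch]).

These proofs find a small knotted arc in a ball that the rest of the curve avoids. Such arcs are not expected when the step length is comparable to the diameter of the whole curve, as in models of DNA packed in a viral capsid. The basic example is Millett's *uniform random polygon* [Mi], which joins $n$ independent uniform points of a cube in cyclic order.

The best result for a model of this kind is due to Even-Zohar, Hass, Linial and Nowik [EHLN]. They show that in the Petaluma model with $2n+1$ petals, every knot type has probability at most $8n^{-1/10}$. They list the uniform random polygon and random grid diagrams as open cases.

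For polygons with independent vertices, the recent paper [GPS] still cites only numerical evidence that unknots become rare. For confined equilateral polygons I likewise know only numerical evidence [DEMRZ]. As I recall, Witte's thesis [Wi] adapts the argument of [EHLN] to grid diagrams, with a polynomial bound, so for grids I claim only the rate as new.

Conway and Gordon [CG] showed that every spatial $K_7$ has a knotted Hamiltonian cycle. For large $n$, the known lower bounds give only a small constant proportion of knotted cycles. For example, at least $(n-1)!/7!$ of the $(n-1)!/2$ Hamiltonian cycles are knotted [BBFHL]; see [MN] for related bounds.

### New results

All embeddings are piecewise linear. Write $\nabla_K(z)=\sum_j a_j(K)z^j$ for the Conway polynomial. For a random knot $K$ put
$$q(K)=\sup_{f\in\mathbb Z[z]}\Pr[\nabla_K=f].$$
Every knot type, including the unknot, has probability at most $q(K)$.

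**Theorem A.** There is an absolute constant $n_0$ with the following property. For $n\ge n_0$ and every embedding of $K_n$ or $K_{n,n}$ in $\mathbb R^3$, a uniformly random Hamiltonian cycle $K$ satisfies
$$q(K)\le \exp(-n^{1/150}).$$
In particular, almost all Hamiltonian cycles are knotted, and they realize at least $\exp(n^{1/150})$ knot types.

**Theorem B.** The following hold for all large $n$.

1. Let $X_1,\dots,X_n$ be independent identically distributed, or merely exchangeable, points of $\mathbb R^3$, almost surely with no four coplanar. The polygon $X_1\cdots X_nX_1$ has $q\le\exp(-n^{1/150})$.
2. The random $n\times n$ grid knot has $q\le\exp(-n^{1/150})$.
3. The Petaluma knot with $n$ petals ($n$ odd) has $q\le\exp(-cn^{1/12})$, for an absolute constant $c>0$.
4. The random polygon with $n$ unit edges confined to a ball of fixed radius $\varrho>1$ has $q\le\exp(-c_\varrho n^{1/68})$, with $c_\varrho>0$.

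Part 1 covers the uniform random polygon, the spherical model of [GPS], and the projected-simplex model of [KR]. The exponents are not optimized. Simulations suggest at least exponential decay, which is not proved here.

### Method

Flapan [Fl] proved that every embedding of a large complete graph contains a knot with $|a_2|$ large. Her argument has two steps:

1. Splice cycles into longer ones. Their linking numbers add, and the pigeonhole principle controls the result.
2. Arrange four linked cycles in a ring. An identity of Taniyama and Yasuhara [TY] then converts linking numbers into values of $a_2$.

We use both steps. Section 2 extends the ring identity to all Conway coefficients. Section 3 shows that one particular linking pattern forces $k$ coefficients to be jointly spread out. Section 4 produces that pattern by splicing and pigeonholing, in a way that preserves the law of the random knot. Section 5 shows that every spatial complete bipartite graph has enough linking to start the process.

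The idea of studying a random knot through many independent two-way switches comes from [EHLN].

## 2. Necklaces

A *necklace* with $m$ *beads* consists of:

- for each $i=1,\dots,m$, two oriented arcs $\gamma_i^0,\gamma_i^1$ with the same initial point and the same terminal point;
- nondegenerate arcs $\sigma_i$, called *strings*, from the end of bead $i$ to the start of bead $i+1$, cyclically.

We require that
$$K(x)=\gamma_1^{x_1}\sigma_1\cdots\gamma_m^{x_m}\sigma_m$$
be a simple closed curve for every $x\in\{0,1\}^m$. The two arcs of one bead may meet, but different beads are disjoint. Let $C_i$ be the 1-cycle $\gamma_i^1-\gamma_i^0$, and put $L_{ij}=\operatorname{lk}(C_i,C_j)$ for $i\ne j$.

Fixing some coordinates of $x$ gives a necklace on the remaining beads, with the same linking numbers.

For a chord diagram $D$, put $w(D)=1$ if the adjacency matrix of its crossing graph is nonsingular over $\mathbb F_2$, and $w(D)=0$ otherwise. Extend knot invariants to singular knots by the rule $v(K_\times)=v(K_+)-v(K_-)$. If $K$ has $p$ double points with chord diagram $D$, then
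$$a_p(K)=w(D),\qquad a_d(K)=0\quad(d<p).\tag{1}$$

This is standard. By the skein relation, $\nabla_K$ is $z^p$ times the Conway polynomial of the oriented smoothing. The constant term of that polynomial is 1 if the smoothing has one component, and 0 otherwise. Its components correspond to the boundary circles of a disc with untwisted bands attached according to $D$. This surface has one boundary circle exactly when its mod 2 intersection form is nonsingular.

A matching of beads defines a chord diagram, using their cyclic order.

**Lemma 1.** The function $x\mapsto a_d(K(x))$ is a multilinear polynomial with integer coefficients and degree at most $2d$. For $|I|=2d$, the coefficient of $\prod_{i\in I}x_i$ is
$$\sum_{\pi}w(\pi)\prod_{\{i,j\}\in\pi}L_{ij},$$
where $\pi$ runs over the perfect matchings of $I$.

For $d=2$ and four beads this is $L_{13}L_{24}$, the identity used by Flapan. The degree bound is due to Goussarov [Go]; see also [BN].

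*Proof.* Allow the strings to have $p$ double points, with chord diagram $D$. When $m+2p\ge 2d$, put
$$S=\sum_x(-1)^{m-|x|}a_d(K(x)).$$
If $m+2p>2d$, put $S'=0$. If $m+2p=2d$, put
$$S'=\sum_\pi w(D\cup\pi)\prod_{\{i,j\}\in\pi}L_{ij},$$
summed over the perfect matchings of all the beads. We prove $S=S'$ by induction on $m$. The case $m=0$ is (1).

Let $m\ge1$. After a small perturbation, the two arcs of each bead meet only at their ends. Move $\gamma_1^1$, by a generic homotopy fixing its ends, to a parallel push-off of $\gamma_1^0$. At the end of the homotopy the type of $K(x)$ does not depend on $x_1$, and every $L_{1j}$ vanishes. So $S=S'=0$ there. It remains to check that $S-S'$ is unchanged at each crossing change.

- *$\gamma_1^1$ passes through $\gamma_1^0$.* No knot type and no linking number changes.
- *$\gamma_1^1$ passes through itself or a string.* Then $S'$ is unchanged. Up to sign, $S$ changes by the alternating sum of a necklace with $m-1$ beads and $p+1$ double points. That sum is zero by induction, since $(m-1)+2(p+1)>2d$.
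- *$\gamma_1^1$ passes through $\gamma_j^\delta$ with $j\neq1$,* say from a negative to a positive crossing. Then $L_{1j}$ changes by $(-1)^{1-\delta}$. The sum $S$ changes by $(-1)^{1-\delta}$ times the alternating sum of a necklace with $m-2$ beads and a new double point joining positions $1$ and $j$. By induction, that sum is the coefficient of $L_{1j}$ in $S'$. So $S$ and $S'$ change equally.

Thus $S=S'$. Finally, the coefficient of $\prod_{i\in I}x_i$ in $a_d(K(x))$ is the sum $S$ for the necklace obtained by fixing $x_i=0$ for $i\notin I$. ∎

## 3. Anti-concentration for clean necklaces

For an integer $k\ge1$, fix the parameters
$$s=32k^2,\qquad N=4sk^3+1,\qquad t=32ks=2^{10}k^3,\qquad R=2^{19}k^8 .$$
They satisfy $R\ge 2Nt+2$.

Define a chord diagram $P(k,h)$ on $4kh$ ordered points as follows. Divide the points into $k$ consecutive *blocks*, and divide each block into four consecutive runs of $h$ points. In block $b$, match the first run to the third in reverse order, giving a family $E_b$ of $h$ nested chords. Match the second run to the fourth in reverse order, giving a family $E_b'$. Two chords cross exactly when one lies in $E_b$ and the other in $E_b'$, for the same $b$.

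A necklace with $4ks$ beads is *clean* if $L_{ij}$ is odd for every chord $\{i,j\}$ of $P(k,s)$, and $L_{ij}\equiv0\pmod{2^N}$ for every other pair.

**Proposition 2.** In a clean necklace, the vector $(a_2,a_4,\dots,a_{2k})(K(x))$ takes any given value for at most a fraction $2^{-k}$ of all $x$.

*Proof.* Let $\Lambda=\mathbb Z_{(2)}$ be the ring of rationals with odd denominator, and put
$$\mathcal A=\Lambda[x_1,\dots,x_{4ks}]/(x_1^2,\dots,x_{4ks}^2).$$

**Step 1: the leading forms.** In $\mathcal A$, define
$$y_b=\sum_{\{i,j\}\in E_b}L_{ij}x_ix_j,\qquad y_b'=\sum_{\{i,j\}\in E'_b}L_{ij}x_ix_j,\qquad \eta_b=y_by_b'.$$
Let $e_j$ be the $j$th elementary symmetric polynomial in $\eta_1,\dots,\eta_k$. Let $g_j\in\mathcal A$ be the part of degree $4j$ of the polynomial $a_{2j}(K(x))$.

A subdiagram of $P(k,s)$ has $w=1$ exactly when each block contributes either no chord, or one chord from each of its two families. In every other case the adjacency matrix has two equal rows or a zero row. Lemma 1 therefore gives
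$$g_j\equiv e_j\pmod{2^N\mathcal A}\qquad(1\le j\le k).\tag{2}$$

**Step 2: reduction to a dimension count.** This step is the Hilbert function method; compare [Sm]. Let $F\subset\{0,1\}^{4ks}$ be a level set of $(a_2,\dots,a_{2k})(K(x))$. Filter the ring of functions $F\to\mathbb Q$ by polynomial degree.

The associated graded ring has dimension $|F|$ and is generated by the $x_i$. In it $x_i^2=0$, because $x_i^2=x_i$ on $F$. Also $g_j=0$, because $a_{2j}(K(x))$ has degree at most $4j$ and is constant on $F$. Hence
$$|F|\le\operatorname{rank}_\Lambda\ \mathcal A/(g_1,\dots,g_k).\tag{3}$$
We know the $g_j$ only modulo $2^N$, so we must keep track of powers of 2 when bounding this rank.

**Step 3: one family.** Let $\mathcal B$ be the subalgebra generated by the $2s$ variables of one family, and let $y$ be the quadratic form of that family. We claim that there is a submodule $U\subset\mathcal B$ with
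$$2^{2s}\mathcal B\subset U+y\mathcal B,\qquad \operatorname{rank}U\le \frac{4^s}{4k}.\tag{4}$$

Odd integers are units in $\Lambda$. After rescaling the variables, we may assume that all coefficients of $y$ are 1.

For each monomial, record which chords contribute exactly one variable, and which variable that is. Multiplication by $y$ preserves this record. So $\mathcal B$ is a direct sum of modules $V_r$, with $\binom sr2^{s-r}$ copies of $V_r$ for each $0\le r\le s$. Here $V_r$ has as basis the subsets of an $r$-element set. The element $y$ acts on it as the operator $Y$ that sends a subset to the sum of its one-element extensions.

Let $Y^*$ be the transpose of $Y$. On level $i$, spanned by the subsets of size $i$, we have $Y^*Y-YY^*=r-2i$. We use the standard $\mathfrak{sl}_2$ decomposition that follows from this identity (see [Pr]):

- $\ker Y^*$ has rank $\binom r{\lfloor r/2\rfloor}$;
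- over $\mathbb Q$, level $i$ is spanned by vectors $Y^jv$, where $v\in\ker Y^*$ lies in level $i-j$ and $0\le j\le r-2(i-j)$;
- $YY^*$ acts on such a vector by the scalar $j(r-2i+j+1)$.

Fix $i$. As $j\ge1$ varies, each of the two factors takes distinct values in $\{1,\dots,r\}$. So the product of the distinct nonzero eigenvalues $\mu$ on level $i$ divides $(r!)^2$. Its 2-adic valuation is therefore at most $2s$.

For any $v$ in level $i$, the vector $\prod_\mu(\mu-YY^*)v$ lies in $\ker YY^*=\ker Y^*$. It is also congruent to $(\prod_\mu\mu)v$ modulo $YV_r$. Hence
$$2^{2s}V_r\subset\ker Y^*+YV_r .$$

Let $U$ be the sum of these kernels. We have $\binom r{\lfloor r/2\rfloor}\le2^r/\sqrt{r+1}$. If $r$ has law $\mathrm{Bin}(s,\tfrac12)$, then $\mathbb E\,(r+1)^{-1}\le2/s$, so
$$\frac{\operatorname{rank}U}{4^s}\le\mathbb E\,(r+1)^{-1/2}\le\sqrt{2/s}=\frac1{4k}.$$
This proves (4).

**Step 4: all families.** The algebra of block $b$ is $\mathcal B\otimes\mathcal B'$, with one factor for each of its families. By (4),
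$$2^{4s}(\mathcal B\otimes\mathcal B')\subset W_b+\eta_b(\mathcal B\otimes\mathcal B'),\qquad W_b=U\otimes\mathcal B'+\mathcal B\otimes U',$$
and $\operatorname{rank}W_b\le 2^{4s}/(2k)$. Tensoring over the blocks gives a submodule $W\subset\mathcal A$ with
$$2^{4sk}\mathcal A\subset W+J,\qquad \operatorname{rank}W\le(2k)^{-k}2^{4ks},$$
where $J$ is the ideal $(\eta_1,\dots,\eta_k)$. Iterating this inclusion $k^2$ times gives
$$2^{N-1}\mathcal A\subset\Lambda[\eta_1,\dots,\eta_k]\,W+J^{k^2}.$$

By a classical theorem of Artin, a polynomial ring in $k$ variables is a free module over its symmetric polynomials. A basis is given by the $k!$ monomials with exponents $0\le\alpha_i<i$. These have degree less than $k^2$, so $J^{k^2}\subset(e_1,\dots,e_k)$. Put $W'=\sum_\alpha\eta^\alpha W$, summed over these $k!$ exponent vectors. Then
$$2^{N-1}\mathcal A\subset W'+(e_1,\dots,e_k),\tag{5}$$
and
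$$\operatorname{rank}W'\le k!\,(2k)^{-k}2^{4ks}\le2^{4ks-k}.$$

**Step 5: conclusion.** Let $Q=\mathcal A/\big(W'+(g_1,\dots,g_k)\big)$. By (2) and (5), we have $2^{N-1}Q\subset2^NQ$. A finitely generated $\Lambda$-module with this property has rank zero. So (3) gives $|F|\le\operatorname{rank}W'\le2^{4ks-k}$. ∎

## 4. Splicing and pigeonholing

Call a necklace *$k$-rich* if it has disjoint intervals of consecutive beads $I_1<\dots<I_t$ such that, for all $a\ne b$, the matrix $(L_{ij})_{i\in I_a,\,j\in I_b}$ has rank at least $R$ over $\mathbb F_2$.

**Theorem 3.** For a $k$-rich necklace and uniformly random $x$, we have $q(K(x))\le2^{1-k}$.

*Proof.* For $a\neq b$, $u\in\mathbb Z^{I_a}$ and $v\in\mathbb Z^{I_b}$, write $L(u,v)=\sum u_iL_{ij}v_j$.

Two configurations $\xi_a^0,\xi_a^1\in\{0,1\}^{I_a}$ give two routes through the interval $I_a$. We regard these routes as one long bead. Its cycle is $\sum_i d_{a,i}C_i$, where $d_a=\xi_a^1-\xi_a^0$. Doing this for every $a$ gives a necklace with $t$ long beads, whose linking numbers are $L(d_a,d_b)$.

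**Choosing the long beads.** Place the diagram $P(k,8s)$ on $\{1,\dots,t\}$, and process its chords one at a time. Suppose the current chord is $\{a,b\}$. Colour each $\xi\in\{0,1\}^{I_a}$ by the list
$$\big(L(\xi,d_c)\bmod 2^N\big)_c ,$$
where $c$ runs over the endpoints of the earlier chords. There are at most $\kappa=2^{Nt}$ colours. Choose $\xi_a^0$ uniformly, and then choose $\xi_a^1$ uniformly from the same colour class. Do the same for $b$, independently.

This construction has three properties.

*(i) If $\{a,c\}$ is not a chord, then $L(d_a,d_c)\equiv0\pmod{2^N}$.* This is enforced by the colouring used for whichever index was processed later.

*(ii) Given all earlier choices, each of $\xi_a^0$ and $\xi_a^1$ is uniform.* Resampling within a colour class preserves the uniform law.

*(iii) Given all earlier choices, $L(d_a,d_b)$ is odd with probability at least $1/4$.* To see this, note that for $u\in\mathbb F_2^{I_a}$,
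$$\Pr[d_a\equiv u]\le2^{-|I_a|}\sum_\xi\frac1{|\text{colour class of }\xi|}\le \kappa\,2^{-|I_a|}.$$
So the density $f_a$ of $d_a \bmod 2$, relative to the uniform probability measure, satisfies $\|f_a\|_2^2\le \kappa$. The same holds for $f_b$.

We now argue as in Lindsey's lemma (see [ChG]). Let $L$ also denote the mod 2 matrix between $I_a$ and $I_b$. For uniform $u$, the vector $L^{\mathsf T}u$ is uniform on a subspace of dimension at least $R$. Cauchy–Schwarz and Parseval give
$$\big|\mathbb E(-1)^{L(d_a,d_b)}\big|=\big|\mathbb E_u\, f_a(u)\widehat{f_b}(L^{\mathsf T}u)\big|\le2^{-R/2}\|f_a\|_2\|f_b\|_2\le 2^{Nt-R/2}\le\tfrac12 .$$
This proves (iii).

**Recovering the uniform law.** Take independent fair bits $\zeta_1,\dots,\zeta_t$. Set $x|_{I_a}=\xi_a^{\zeta_a}$, and choose all other coordinates of $x$ uniformly. For each fixed $\zeta$, applying (ii) chord by chord shows that $x$ is uniform.

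**Extracting a clean necklace.** Call a chord $\{a,b\}$ odd if $L(d_a,d_b)$ is odd. By (iii), the number of odd chords in each of the $2k$ families stochastically dominates $\mathrm{Bin}(8s,\frac14)$. By Chernoff's bound, every family has at least $s$ odd chords, except with probability at most $2ke^{-s/4}\le2^{-k}$.

Condition on all the $\xi$'s, and suppose that every family has at least $s$ odd chords. Select $s$ of them from each family. Condition further on the bits $\zeta_a$ outside the selected chords, and on the coordinates of $x$ outside the intervals. By (i), what remains is a clean necklace, and its bits are still uniform.

By Proposition 2, any given Conway polynomial has conditional probability at most $2^{-k}$. Adding the exceptional probability proves the theorem. ∎

## 5. Intrinsic linking has high rank

In this section, cycles and linking numbers are taken mod 2. A *square* is a 4-cycle. Every cycle in a complete bipartite graph is a sum of squares on its own vertex set.

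We use Sachs's theorem [Sa]: *every spatial $K_{4,4}$ contains two disjoint squares with odd linking number.*

Put
$$M=32R^2,\qquad \ell=M^8R.$$

**Lemma 4.** Let $H$ be a spatial $K_{M,M}$, and let $\varphi:H_1(H;\mathbb F_2)\to\mathbb F_2^r$ be linear, with $r<R$. Then $H$ contains vertex-disjoint mod 2 cycles $A,B$ with $\varphi(A)=0$ and $\operatorname{lk}(A,B)=1$.

*Proof.* As long as the image of $\varphi$ can be made smaller by deleting at most $32R$ vertices from each side, make such a deletion. This happens at most $R-1$ times. We reach a complete bipartite subgraph $H'$ with at least $32R$ vertices on each side. The image $V=\varphi(H_1(H';\mathbb F_2))$ is unchanged by any further deletion of that size.

Choose a copy $H_0$ of $K_{4,4}$ in $H'$. Extend $\varphi|_{H_1(H_0)}$ to a linear map from the edge space of $H_0$ to $V$, and let $v_e$ be its value on the edge $e$.

For each of the 16 edges $e$ in turn, choose a cycle $Z_e$ in $H'$ such that:

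- $\varphi(Z_e)=v_e$;
- $Z_e$ is a sum of at most $r$ squares;
- $Z_e$ avoids the vertices of $H_0$ and of all earlier $Z_f$.

This is possible because at most $4+30r\le32R$ vertices on each side are forbidden. The images of the remaining squares therefore still span $V$.

For a square $A$ of $H_0$, put $\widehat A=A+\sum_{e\in A}Z_e$. Then $\varphi(\widehat A)=0$. Disjoint squares $A,B$ give vertex-disjoint cycles $\widehat A,\widehat B$.

Write each $Z_e$ as an edge-disjoint union of circles, and push these slightly apart at common vertices. Splice each circle into $e$ along a thin band. Choose the bands pairwise disjoint, and missing $H_0$ and all the circles except at their ends. This gives a new embedding of $K_{4,4}$, in which disjoint squares $A,B$ have linking number $\operatorname{lk}(\widehat A,\widehat B)$. By Sachs's theorem, one of these numbers is 1. ∎

**Lemma 5.** In any spatial $K_{6\ell,6\ell}$, let $A_1,\dots,A_\ell,B_1,\dots,B_\ell$ be a uniformly random sequence of pairwise disjoint squares. With probability at least $1/2$, the matrix $G=(\operatorname{lk}(A_i,B_j))$ has rank at least $R$ over $\mathbb F_2$.

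*Proof.* Choose $M$ further vertices on each side, uniformly and in random order. They span a labelled copy $H$ of $K_{M,M}$.

Fix an ordered pair $(A,B)$ of disjoint squares of the labelled $K_{M,M}$. Let $G^+$ be the matrix $G$ with a row added for $A$ and a column added for $B$. Call the pair *bad* if $\operatorname{rank}G<R$ and $\operatorname{rank}G^+>\operatorname{rank}G$. In that case $\operatorname{rank}G^+\le R+1$.

In any matrix, deleting one row and one column preserves the rank unless one of them meets a fixed maximal nonsingular submatrix. The law of $G^+$ is invariant under permutations of its rows, and under permutations of its columns. Hence
$$\Pr[(A,B)\text{ is bad}]\le\frac{2(R+1)}{\ell+1}\le\frac4{M^8}.$$
There are at most $M^8/16$ pairs. So with probability at least $3/4$, no pair is bad.

Suppose that no pair is bad, but $r=\operatorname{rank}G<R$. Let $G_0$ be a nonsingular $r\times r$ submatrix, with row set $I$ and column set $J$. For cycles $A,B$ of $H$, define
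$$\varphi(A)=(\operatorname{lk}(A,B_j))_{j\in J},\qquad\psi(B)=(\operatorname{lk}(A_i,B))_{i\in I}.$$
For disjoint squares $A,B$ of $H$, the matrix obtained by bordering $G_0$ is singular. Therefore
$$\operatorname{lk}(A,B)=\varphi(A)^{\mathsf T}G_0^{-1}\psi(B),$$
where the right side is 0 if $r=0$. By bilinearity, this holds for all vertex-disjoint cycles $A,B$ of $H$. That contradicts Lemma 4. ∎

## 6. Proofs of the main theorems

For each model we build a random necklace such that, for every fixed $x$, the knot $K(x)$ has the law of the random knot $K$. Theorem 3 then gives
$$q(K)\le2^{1-k}+\Pr[\text{the necklace is not }k\text{-rich}].\tag{6}$$

### Proof of Theorem A

List the vertices in uniformly random order, alternating between the two sides in the case of $K_{n,n}$. Let $k$ be maximal subject to $6t^2\ell\le n$. Since $t^2\ell$ is a constant multiple of $k^{142}$, we have $k\ge cn^{1/142}$ for large $n$, with $c>0$ absolute.

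Divide the first $6t^2\ell$ positions into windows of six. In a window $(v_1,\dots,v_6)$, form a bead from the two paths
$$v_1v_2v_3v_4v_5\qquad\text{and}\qquad v_1v_4v_3v_2v_5 .$$
The rest of the Hamiltonian cycle forms the strings. Each fixed $x$ permutes the positions and preserves their parity, so $K(x)$ is a uniform Hamiltonian cycle. Modulo 2, the cycle of the bead is the square $v_1v_2v_5v_4$, which alternates between odd and even positions.

Divide the beads into $t$ intervals of $t\ell$ beads. Fix two of the intervals. Split their beads into $t$ *trials*, each consisting of $\ell$ beads from each interval. For every trial, condition on the set of vertices in the odd positions of its windows, and on the set in the even positions. These two sets span a spatial $K_{6\ell,6\ell}$.

Under this conditioning the trials are independent, and each has the law considered in Lemma 5. So the linking matrix between the two intervals has rank less than $R$ with probability at most $2^{-t}$. A union bound over pairs of intervals, together with (6), gives
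$$q(K)\le2^{1-k}+t^22^{-t}\le3\cdot2^{-k}.$$
This is at most $\exp(-n^{1/150})$ for large $n$, uniformly in the embedding. ∎

### Proof of Theorem B(1)

Almost surely, the segments $X_iX_j$ form an embedded $K_n$. Applying an independent uniform permutation to the points does not change the law of the polygon. Conditional on the points, the permuted polygon is a uniform Hamiltonian cycle of this embedding. Apply Theorem A. ∎

### Proof of Theorem B(2)

The random grid knot visits the $n$ columns and $n$ rows alternately, in two independent uniform orders. Vertical segments pass over horizontal ones.

Place the column segments at height 1 and the row segments at height 0. Join each column to each row by a post at their grid point. Contracting each of the $2n$ segments to a point gives a spatial $K_{n,n}$. Its uniform Hamiltonian cycle has the knot type of the random grid knot. Apply Theorem A. ∎

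### Proof of Theorem B(3)

A petal diagram is a closed plane curve whose only multiple point is its centre, through which it passes $n$ times. The Petaluma knot is obtained by giving these $n$ strands independent uniform heights in $(0,1)$.

Sample two independent heights $h_i^0,h_i^1$ for each strand. Keep short arcs at the petal tips at height 0, and use them as strings. Let $\gamma_i^\epsilon$ be a lift of the arc between consecutive tips that passes over the centre at height $h_i^\epsilon$. Counting the crossings of $C_i$ over $C_j$ gives
$$L_{ij}\equiv\#\{(\epsilon,\delta):h_i^\epsilon>h_j^\delta\}\pmod2 .$$

Divide $(\frac12,1)$ into equal intervals $J_1<\dots<J_{2R}$. For $1\le\alpha,\beta\le R$, say that a bead has

- type $\alpha$ if $h^0\in(0,\frac14)$ and $h^1\in J_{2\alpha-1}$;
- type $\beta'$ if $h^0\in(\frac14,\frac12)$ and $h^1\in J_{2\beta}$.

Beads of types $\alpha$ and $\beta'$ have odd linking number exactly when $\alpha\le\beta$. This gives a triangular matrix of rank $R$.

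Take $t$ intervals of $\lfloor n/t\rfloor$ beads. If each contains all $2R$ types, the necklace is $k$-rich. Each type has probability $1/(16R)$, so this fails with probability at most
$$2Rt\exp\!\big(-\lfloor n/t\rfloor/(16R)\big).$$
Since $tR=2^{29}k^{11}$, this is at most $2^{-k}$ when $k=\lfloor c_1n^{1/12}\rfloor$ and $c_1>0$ is small. Apply (6). ∎

### Proof of Theorem B(4)

Let $\Omega$ be the open ball of radius $\varrho$ about the origin. The model is a walk with $n$ independent uniform unit steps, conditioned to close up and to stay in $\Omega$. It may start at the origin or at a uniform point of $\Omega$. Constants below may depend on $\varrho$.

**A mixing estimate.** Let $T(u,dv)$ be the uniform probability measure on the unit sphere about $u$, restricted to $\Omega$ and not renormalized. The two-step kernel has density
$$T^2(u,v)=\frac{\theta(u,v)}{8\pi|u-v|}\qquad(0<|u-v|<2),$$
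and 0 otherwise. Here $\theta(u,v)$ is the fraction of the circle at unit distance from both $u$ and $v$ that lies in $\Omega$.

This formula is symmetric and lower semicontinuous on $\overline\Omega\times\overline\Omega$. By Fatou's lemma, $T^4$ is also lower semicontinuous. It is positive on the diagonal, because $\varrho>1$ implies $T(u,\Omega)>0$ for all $u\in\overline\Omega$. By compactness, $T^4$ is bounded below by a positive constant near the diagonal. Chaining along segments then gives an integer $j$ with $T^j\ge c>0$ on $\Omega\times\Omega$. Also $T^{2j+2}$ is bounded above, since the corresponding density of the unconfined walk is bounded.

**The necklace.** Condition on every $(2j+2)$th vertex, leaving one possibly longer piece at the end, which we do not use. The pieces are then independent. In each piece, let $u,v,w$ be the three middle vertices. Let $v'$ be a conditionally independent copy of $v$, given all the other vertices. The paths $uvw$ and $uv'w$ form a bead. Each $K(x)$ has the law of the original polygon, and is almost surely simple.

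Let $\mu$ be the translation-invariant measure on rhombi $uvwv'$ defined as follows: $u$ has Lebesgue measure, $v-u$ and $w-v$ are uniform unit vectors, and $v'$ is uniform on the circle at unit distance from $u$ and $w$. By the mixing estimate, the conditional law of each bead dominates a fixed positive multiple of $\mu$ restricted to $\Omega^4$. For small $\varepsilon$, the rhombi whose vertices are within $\varepsilon$ of those of a given unit square have $\mu$-measure at least $c\varepsilon^{3+2+2+1}=c\varepsilon^8$.

**Richness.** In coordinates $(X,Y,Z)$, consider the two unit squares
$$A=\{Z=0,\ \max(|X|,|Y|)=\tfrac12\},$$
$$B=\{Y=0,\ |X-\tfrac1{\sqrt2}+\tfrac35|+|Z-\tfrac1{10}|=\tfrac1{\sqrt2}\}.$$
Both lie in the open unit ball. They meet only at $(-\frac12,0,0)$, which is interior to an edge of each, and those two edges are not parallel. Let $\nu$ be a unit normal to both edges. For small $|\tau|$, the distance from $A+\tau\nu$ to $B$ is $|\tau|$. Their linking number changes by one as $\tau$ passes through 0.

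Put $\varepsilon=\varepsilon_0/R$, with $\varepsilon_0$ a small constant. For $1\le\alpha,\beta\le R+1$, say that a bead has

- type $\alpha$ if its vertices are within $\varepsilon/3$ of those of $A+2\alpha\varepsilon\nu$;
- type $\beta'$ if its vertices are within $\varepsilon/3$ of those of $B+(2\beta-1)\varepsilon\nu$.

Modulo 2, beads of types $\alpha$ and $\beta'$ have linking number $\lambda+\mathbf 1[\alpha\ge\beta]$, for a constant $\lambda$. This matrix has rank at least $R$.

Each type has probability at least $cR^{-8}$. Divide the beads into $t$ nearly equal intervals. If each interval contains every type, the necklace is $k$-rich. This fails with probability at most
$$(2R+2)\,t\exp\!\big(-c'n/(tR^8)\big).$$
Since $tR^8$ is a constant multiple of $k^{67}$, this is at most $2^{-k}$ when $k=\lfloor c_2n^{1/68}\rfloor$ and $c_2>0$ is small. Apply (6). ∎
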